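\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\T{{\mbox{\rm\tiny T}}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sos}{sos}

\begin{document}

\begin{frontmatter}

\title{Additive approximation of tensor spectral norms in time $(1/\eps)^{O(1/\eps)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral norm of a tensor of fixed order is to be computed with error at
most $\eps$ times its Frobenius norm. Known schemes for this task take time
exponential in $1/\eps^{2}$. A deterministic algorithm is given whose cost is a
polynomial in the size of the tensor plus $(1/\eps)^{O(1/\eps)}$. The power of
$1/\eps$ in the exponent cannot be lowered if the conjectured running time for
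tensor principal component analysis is correct. The algorithm rests on a
dimension-free error bound: level $D$ of the sum-of-squares hierarchy
determines the maximum of a form on the sphere to within $O(1/D)$ times its
Frobenius norm. The same exponential term is obtained for optimization over
separable quantum states and for the Hilbert--Schmidt distance to them. A
dimension-free de Finetti theorem with rate $1/N$ also follows for bosonic
states with positive partial transposes.
\end{abstract}

\end{frontmatter}

\section{Introduction}
\label{SEC:intro}

Many computations with multiway data begin by finding the rank-one array that
is most correlated with a given array. For a tensor $T$ of order $q$, the
largest correlation is the spectral norm
\[
\|T\|_{\sigma}=\max\left\{|T(u_{1},\ldots,u_{q})|:\ \|u_{1}\|=\cdots=\|u_{q}\|=1\right\}.
\]
It is the basic step of greedy tensor decomposition and the likelihood ratio
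statistic in tensor principal component analysis (PCA) \citep{RM14}. In quantum
information, it measures how close a pure state is to a product state. For
$q=2$ it is the top singular value, but for $q\geq 3$ it is NP-hard to compute
\citep{HL13}.

Fernandez de la Vega, Karpinski, Kannan and Vempala \citep{DKKV05} showed that
the problem becomes tractable if an error of $\eps\|T\|_{F}$ is allowed, where
$\|T\|_{F}$ is the Frobenius norm. Their algorithm takes time
$n^{O(1/\eps^{2})}$ in dimension $n$. The dimension can be removed from the
exponential term: a truncated multilinear singular value decomposition
\citep{DDV00} leaves $O(1/\eps^{2})$ coordinates, which can be searched with a
net. Shi and Wu \citep{SW15} used nets to optimize over separable states in
time exponential in $1/\eps^{2}$, up to logarithms, for observables of bounded
Frobenius norm. The Euclidean separability test of Brand\~{a}o, Christandl and
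Yard \citep{BCY11} has $1/\eps^{2}$ in its exponent as well. So does the
low-rank approximation scheme of Song, Woodruff and Zhong \citep{SWZ19} when it
is used for the present task, since it must be run with relative error
$\eps^{2}$. As far as we know, the correct power of $1/\eps$ has remained
undetermined.

The main alternative to nets is the sum-of-squares hierarchy \citep{L01,P00}.
On the sphere, its error at level $D$ is $O(n/D)$, and even $O(n^{2}/D^{2})$,
times the range of the objective; see \citep{DW12,FF21}. These bounds are
informative only for $D$ above $n$, and here $n$ is of order $1/\eps^{2}$ even
after truncation. Rounding by reweighting \citep{BKS14,BKS17} can succeed at
lower levels. Recently, Jeronimo, Wu and Xu \citep{JWX26} obtained an
$O(\sqrt{n}/N)$ de Finetti bound in trace norm for bosonic states on $N$ sites.
They also found that the best dimension-free rate for such states in the
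Frobenius norm is $N^{-1/2}$, which again corresponds to $1/\eps^{2}$ levels.

In this paper we show that $O(1/\eps)$ levels of the real sum-of-squares
hierarchy are enough, for every fixed order and in every dimension. We treat a
solution of the relaxation as a prior and update it with simulated unbiased
observations of the unknown vector. This is a form of correlation rounding
\citep{BRS11,RT12} and a discrete analogue of Eldan's stochastic localization
\citep{E13,E20}. After about $K$ updates, the usual argument bounds the
Frobenius norm of the posterior covariance by $O(K^{-1/2})$, and this is the
error of rounding to the posterior mean. We instead keep the quadratic term of
the objective around that mean and reproduce it exactly. The main work is to
show that the cubic and higher terms contribute only $O(1/K)$. In stochastic
localization, third moments drive the fluctuations of the covariance matrix
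\citep{E13}. We use this relation in the opposite direction: a log-determinant
potential limits the total fluctuation, and hence limits the higher moments.

Section 2 defines the relaxation and the two-stage rounding procedure.
Section 3 states the error bound, the running time and a matching conditional
lower bound. Section 4 applies the results to separable quantum states, and
Section 5 lists what remains open. The longer proofs are collected in the
Appendix.

\section{Relaxation and Proposed Algorithm}
\label{SEC:algorithm}

Let $T\in(\R^{n})^{\otimes q}$ be a symmetric tensor and let
$f(x)=\langle T,x^{\otimes q}\rangle$ be the associated form. General tensors
are reduced to this case in Theorem \ref{THM:time}. We write $T(x^{j},\ldots)$
when $j$ arguments of $T$ are equal to $x$, and a dot for an argument left
free. Vectors carry the Euclidean norm, and $\preceq$ is the positive
semidefinite order.

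Let $\mathcal{P}_{r}$ be the space of functions on the unit sphere $S^{n-1}$
that are given by polynomials of degree at most $r$. A \textit{pseudo-expectation
of level} $D$ is a linear functional $\Lambda$ on $\mathcal{P}_{2D}$ with
$\Lambda[1]=1$ and $\Lambda[p^{2}]\geq 0$ for all $p\in\mathcal{P}_{D}$. It acts
entrywise on arrays and satisfies the Cauchy--Schwarz inequality on
$\mathcal{P}_{D}$. The value of the relaxation is
\[
\sos_{D}(f)=\max\left\{\Lambda[f]:\ \Lambda\text{ has level }D\right\}
\ \geq\ \max_{S^{n-1}}f .
\]

To round $\Lambda$, fix a multiset $\mathcal{S}\subset\{-1,1\}^{n}$ such that,
for a uniform element of $\mathcal{S}$, any four or fewer coordinates are
independent fair signs. One of size $O(n^{2})$ can be built in polynomial time
\citep{ABI86}. A \textit{batch} is a tuple
$\omega=(s_{1},\ldots,s_{q})\in\mathcal{S}^{q}$. Put
\begin{equation}
\ell_{s}(x)=\frac{(1+\langle s,x\rangle)^{2}}{2|\mathcal{S}|},\qquad
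L_{\omega}=\prod_{i=1}^{q}\ell_{s_{i}},\qquad
\xi_{j}=\xi_{j}(\omega)=s_{1}\otimes\cdots\otimes s_{j},
\label{DEF:design}
\end{equation}
with $\xi_{0}=1$. Theorem \ref{THM:design} below shows that $L_{\omega}(x)$ is a
probability distribution on batches for each $x\in S^{n-1}$, and that $\xi_{j}$
is an unbiased estimator of $x^{\otimes j}$ under it.

Let $\Lambda_{0}=\Lambda$ have level $D\geq 4q$, and set
\begin{equation}
K=\lfloor D/(2q)\rfloor-1\ \geq\ D/(6q).
\label{DEF:K}
\end{equation}
For $k=0,\ldots,2K-1$, draw a batch $\omega$ with probability
$\Lambda_{k}[L_{\omega}]$ and define
\begin{equation}
\Lambda_{k+1}[p]=\Lambda_{k}[L_{\omega}p]\big/\Lambda_{k}[L_{\omega}].
\label{DEF:update}
\end{equation}
Since $L_{\omega}$ is the square of a polynomial of degree $q$, each
$\Lambda_{k}$ with $k\leq 2K$ is a pseudo-expectation of level $D-qk\geq 2q$.
Its mean and covariance,
\[
m_{k}=\Lambda_{k}[x],\qquad
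\Sigma_{k}=\Lambda_{k}\left[(x-m_{k})(x-m_{k})^{\T}\right],
\]
satisfy $\Sigma_{k}\succeq 0$ and $\|m_{k}\|^{2}+\tr\Sigma_{k}=1$.

The first $K$ updates form a pilot stage. They reduce the variance in the
directions to which $f$ is sensitive. Candidates are produced at the second
stage, $K\leq k<2K$. Write $\Sigma_{k}=\sum_{i}\lambda_{i}v_{i}v_{i}^{\T}$ with
orthonormal $v_{i}$, and form
\begin{equation}
w=m_{k}+z,\qquad z=\sum_{i=1}^{n}s(i)\sqrt{\lambda_{i}}\,v_{i},\qquad s\in\mathcal{S},
\label{DEF:candidate}
\end{equation}
where $s(i)$ is the $i$th coordinate of $s$. The \textit{candidate set}
$\mathcal{C}(\Lambda)$ consists of the zero vector and of all $w/\|w\|$ with
$w\neq 0$. Here $s$ ranges over $\mathcal{S}$, $k$ over the second stage, and the
batches over all sequences of positive probability. This set has $(2n)^{O(D)}$
elements and can be listed deterministically. The algorithm returns the
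candidate at which $f$ is largest.

\vskip .1in \noindent\textbf{Remark 1.} For accuracy $\eps$, we first restrict
$f$ to a subspace of dimension $O(1/\eps^{2})$ and then take $D=O(1/\eps)$. The
subspace is spanned by the leading eigenvectors of the positive semidefinite
matrix $G$ defined by
\begin{equation}
v^{\T}Gv=\|T(v,\cdot,\ldots,\cdot)\|_{F}^{2},\qquad\text{so that}\quad \tr G=\|T\|_{F}^{2}.
\label{DEF:G}
\end{equation}
The restriction only saves time. The error bound for the rounding holds without
it.

\section{Properties of the Algorithm}
\label{SEC:property}

\subsection{Unbiasedness and Variance}

The analysis uses two properties of the design (\ref{DEF:design}). The
estimators $\xi_{j}$ are unbiased, and their second moment in each direction is
bounded independently of $n$. The second property must hold under
pseudo-expectations, and not only at points of the sphere.

\begin{theorem}
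\label{THM:design}
Let $0\leq j\leq q$. Then $\sum_{\omega}L_{\omega}(x)\xi_{j}=x^{\otimes j}$ on
$S^{n-1}$. Moreover, for every pseudo-expectation $\Lambda$ of level at least
$q+2$ and every affine map $p:\R^{n}\rightarrow(\R^{n})^{\otimes j}$,
\begin{equation}
\sum_{\omega}\Lambda\left[L_{\omega}\langle\xi_{j},p\rangle^{2}\right]
\leq 2^{j}\Lambda\left[\|p\|_{F}^{2}\right].
\label{EQ:variance}
\end{equation}
\end{theorem}

\noindent\textbf{Proof.} Expanding the square in $\ell_{s}$ and using four-wise
independence gives, on the sphere,
\[
\sum_{s}\ell_{s}=1,\qquad \sum_{s}\ell_{s}\,s=x,\qquad
V\equiv\sum_{s}\ell_{s}\,ss^{\T}=I+xx^{\T}-\diag(x)^{2}.
\]
Taking tensor products proves the first assertion and shows that
$\sum_{\omega}L_{\omega}\xi_{j}\xi_{j}^{\T}=V^{\otimes j}$.

By its definition, $V=RR^{\T}$ for a matrix $R$ with affine entries. On the
sphere,
\[
2I-V=(I-xx^{\T})^{2}+\diag(x)^{2},
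\]
which has a factorization of the same kind with entries of degree at most two.
Hence
\[
2^{j}I-V^{\otimes j}=\sum_{i=1}^{j}2^{j-i}\,V^{\otimes(i-1)}\otimes(2I-V)\otimes I^{\otimes(j-i)}
\]
has such a factorization with entries of degree at most $j+1$. It follows that
$p^{\T}(2^{j}I-V^{\otimes j})p$ is a sum of squares of elements of
$\mathcal{P}_{q+2}$. Applying $\Lambda$ gives (\ref{EQ:variance}).
\hfill$\square$

\subsection{Assumptions}

The first two items below are conventions. The third is a complexity
hypothesis, and it is used only for the lower bound in Theorem \ref{THM:lower}.

\begin{enumerate}
\item[(A1)] \textit{The order $q\geq 2$ is fixed. The letter $C$ and the
notation $O(\cdot)$ refer to constants that depend only on $q$ and may change
from line to line.}

\item[(A2)] \textit{Running time is the number of arithmetic operations,
including square roots. A spectral decomposition of a symmetric $n\times n$
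matrix costs $O(n^{3})$.}

\item[(A3)] \textit{Let $W$ be an $n\times n\times n$ array of independent
standard normal variables, and let $v$ be uniform on $\{\pm n^{-1/2}\}^{n}$ and
independent of $W$. For all $0<\gamma<1/4$ and $0<\beta<1-4\gamma$, no
randomized algorithm with running time $\exp\{O(n^{\beta})\}$ distinguishes $W$
from $W+n^{1/2+\gamma}v^{\otimes 3}$ with error probabilities tending to zero.}
\end{enumerate}

\vskip .1in \noindent\textbf{Remark 2.} Assumption (A3) is the conjectured
trade-off between signal strength and running time in tensor PCA. The exponent
$1-4\gamma$ is attained, up to lower order terms, by the algorithms of
\citep{BGL17,WEM19}, and it is the one predicted by the low-degree likelihood
ratio \citep{KWB19}. It is an unproved average-case assumption.

\subsection{Accuracy and running time of the algorithm}

Our main result bounds the loss in rounding. The constant does not depend on
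the dimension, and there is no logarithmic factor.

\begin{theorem}
\label{THM:main}
Under (A1), let $\Lambda$ be a pseudo-expectation of level $D\geq 4q$ on
$S^{n-1}$. For every symmetric tensor $T$ of order $q$, with form $f$,
\begin{equation}
\Lambda[f]\leq\max_{x\in\mathcal{C}(\Lambda)}f(x)+\frac{C\|T\|_{F}}{D}
\label{EQ:rounding}
\end{equation}
and
\begin{equation}
0\leq\sos_{D}(f)-\max_{S^{n-1}}f\leq\frac{C\|T\|_{F}}{D}.
\label{EQ:sos}
\end{equation}
Furthermore, there is a probability measure $\mu$ on $S^{n-1}$ with
\begin{equation}
\left\|\Lambda[x^{\otimes q}]-\int x^{\otimes q}\,d\mu(x)\right\|_{F}\leq\frac{C}{D}.
\label{EQ:moments}
\end{equation}
\end{theorem}

Together with the restriction in Remark 1, this yields the approximation
scheme.

\begin{theorem}
\label{THM:time}
Under (A1) and (A2), each of the following tasks can be carried out
deterministically, for any $0<\eps\leq 1/2$, in time
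\[
O(n^{q+1})+(1/\eps)^{O(1/\eps)}.
\]
\begin{enumerate}
\item[(i)] Given a symmetric $T\in(\R^{n})^{\otimes q}$, find $\hat{x}$ with
$\|\hat{x}\|\leq 1$ and $f(\hat{x})\geq\max_{\|x\|\leq 1}f(x)-\eps\|T\|_{F}$.
\item[(ii)] Given any real or complex tensor $T$ of order $q$ with all side
lengths at most $n$, find unit vectors $u_{1},\ldots,u_{q}$ with
$|T(u_{1},\ldots,u_{q})|\geq\|T\|_{\sigma}-\eps\|T\|_{F}$.
\end{enumerate}
\end{theorem}

Under (A3), the first power of $1/\eps$ is the right one. This holds even if
only the value is required and the dimension is allowed in the base.

\begin{theorem}
\label{THM:lower}
Under (A1)--(A3), let $q\geq 3$ and $0<\alpha<1$. No randomized algorithm with
running time $n^{O(\eps^{-\alpha})}$ estimates $\|T\|_{\sigma}$ to within
$\eps\|T\|_{F}$, with probability at least $2/3$, for all $\eps$ and all
$T\in(\R^{n})^{\otimes q}$.
\end{theorem}

Theorems \ref{THM:main}--\ref{THM:lower} are proved in Appendix A.4.

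\section{Separable Quantum States}
\label{SEC:quantum}

Fix the number $r$ of parties, and let
$\mathcal{H}=\C^{n_{1}}\otimes\cdots\otimes\C^{n_{r}}$. A \textit{state} is a
positive semidefinite matrix of trace one. The set $\mathrm{Sep}$ of separable
states is the convex hull of the \textit{product states}
$u_{1}u_{1}^{*}\otimes\cdots\otimes u_{r}u_{r}^{*}$, where the $u_{i}$ are unit
vectors. For matrices, the Frobenius norm is also called the Hilbert--Schmidt
norm. The next theorem treats the Frobenius norm problems studied in
\citep{BCY11,SW15}.

\begin{theorem}
\label{THM:sep}
Under (A2), for fixed $r$ and any $0<\eps\leq 1/2$, each of the following tasks
can be carried out deterministically in time
$(\dim\mathcal{H}/\eps)^{O(1)}+(1/\eps)^{O(1/\eps)}$.
\begin{enumerate}
\item[(i)] Given a Hermitian matrix $M$, find a product state $\pi$ with
\[
\tr(M\pi)\geq\max_{\sigma\in\mathrm{Sep}}\tr(M\sigma)-\eps\|M\|_{F}.
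\]
\item[(ii)] Given a state $\rho$, find an explicit mixture $\hat{\sigma}$ of
product states with
\[
\|\rho-\hat{\sigma}\|_{F}\leq\min_{\sigma\in\mathrm{Sep}}\|\rho-\sigma\|_{F}+2\eps .
\]
\end{enumerate}
\end{theorem}

The moment bound (\ref{EQ:moments}) also has a quantum form. A state on
$(\C^{n})^{\otimes N}$ is \textit{bosonic} if its range consists of symmetric
tensors. We write $\rho_{t}$ for its marginal on $t$ sites.

\begin{theorem}
\label{THM:definetti}
Let $\rho$ be a bosonic state on $(\C^{n})^{\otimes N}$ whose partial transpose
on every set of sites is positive semidefinite. If $N\geq 8t$, there is a
probability measure $\mu$ on the unit sphere of $\C^{n}$ such that
\[
\left\|\rho_{t}-\int(uu^{*})^{\otimes t}\,d\mu(u)\right\|_{F}\leq\frac{C_{t}}{N},
\]
where $C_{t}$ depends only on $t$.
\end{theorem}

\vskip .1in \noindent\textbf{Remark 3.} Without the condition on partial
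transposes, the best dimension-free rate is $N^{-1/2}$ \citep{JWX26}. Thus the
partial transpose constraints, which are part of the hierarchy of
\citep{DPS04}, give a quadratic gain uniformly in the dimension. A quadratic gain
in fixed dimension, from $1/N$ to $1/N^{2}$ in trace norm, was found in
\citep{NOP09}. Theorems \ref{THM:sep} and \ref{THM:definetti} are proved in
Appendix A.5.

\section{Discussion}
\label{SEC:discussion}

We have lowered the exponent for additive approximation of tensor spectral norms
from $1/\eps^{2}$ to $(1/\eps)\log(1/\eps)$, for every fixed order. All the upper
bounds are unconditional. The gain comes from using the posterior covariance in
the rounding, so that only terms of order three and higher count as error.

The optimality statement is conditional on (A3). We have not proved it under a
worst-case assumption such as the exponential time hypothesis, nor have we given
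an unconditional example on which (\ref{EQ:sos}) is tight. We also do not know
whether the factor $\log(1/\eps)$ in the exponent can be removed.

Finally, our constants grow at least exponentially with $q$, and the algorithm
solves a large semidefinite program. The results concern asymptotic complexity,
and no claim is made about practical speed.

\vspace{0.5cm}
\noindent\textbf{Appendix}\vspace{.2cm}

\renewcommand{\thelemma}{A.\arabic{lemma}}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

In A.1--A.3 we assume $\|T\|_{F}=1$, so that $\tr G=1$. Let $E$ denote
expectation over the batches, and $E_{k}$ expectation over the batch $\omega$
drawn at step $k$, given the earlier ones. Averages over the second stage are
written as
\[
\overline{E}X_{k}=\frac{1}{K}\sum_{k=K}^{2K-1}EX_{k}.
\]
For any family of functions $p_{\omega}\in\mathcal{P}_{q}$, the update
(\ref{DEF:update}) gives
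\begin{equation}
E_{k}\Lambda_{k+1}[p_{\omega}]=\sum_{\omega}\Lambda_{k}[L_{\omega}p_{\omega}].
\label{EQ:tower}
\end{equation}
Batches of probability zero do not affect this identity. Indeed, if
$L_{\omega}=g^{2}$ and $\Lambda_{k}[g^{2}]=0$, then
$\Lambda_{k}[g\cdot gp_{\omega}]=0$ by the Cauchy--Schwarz inequality, because
$\Lambda_{k}$ has level at least $2q$. Since $2q\geq q+2$, Theorem
\ref{THM:design} applies to every $\Lambda_{k}$. Taking $p$ constant in
(\ref{EQ:variance}) gives
\begin{equation}
E_{k}\,\xi_{j}\xi_{j}^{\T}\preceq 2^{j}I.
\label{EQ:xi}
\end{equation}

At step $k$ we write $y=x-m_{k}$, $\Delta_{k}=m_{k+1}-m_{k}=\Lambda_{k+1}[y]$ and
$Q_{k}=E_{k}\Delta_{k}\Delta_{k}^{\T}$. By (\ref{EQ:tower}),
\begin{equation}
\Lambda_{k+1}[yy^{\T}]=\Sigma_{k+1}+\Delta_{k}\Delta_{k}^{\T},\qquad
E_{k}\Sigma_{k+1}=\Sigma_{k}-Q_{k}.
\label{EQ:total}
\end{equation}

\vspace{.2cm}
\noindent\textbf{A.1. Fluctuations of the Mean}

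The first lemma is a version, for the design (\ref{DEF:design}), of the
covariance estimates that are standard in correlation rounding and localization;
compare \citep{BRS11,E20}. The pilot stage is used for the last bound.

\begin{lemma}
\label{LEM:mean}
For $k<2K$ and $0\leq j\leq q$,
\begin{equation}
\Sigma_{k}^{2}\preceq 2Q_{k},\qquad
\left\|\Lambda_{k}[x^{\otimes j}]-m_{k}^{\otimes j}\right\|_{F}\leq C(\tr Q_{k})^{1/2}.
\label{EQ:pointwise}
\end{equation}
Moreover,
\begin{equation}
\overline{E}\tr Q_{k}\leq\frac{1}{K},\qquad
\overline{E}\tr(G\Sigma_{k}^{2})\leq\frac{4}{K^{2}}.
\label{EQ:averages}
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} Let $R_{j}=\Lambda_{k}[y(x^{\otimes j})^{\T}]$, an
$n\times n^{j}$ matrix. By (\ref{EQ:tower}) and unbiasedness,
$R_{j}=E_{k}\Delta_{k}\xi_{j}^{\T}$. For vectors $a$ and $b$, the
Cauchy--Schwarz inequality and (\ref{EQ:xi}) give
\[
(a^{\T}R_{j}b)^{2}\leq 2^{j}\,(a^{\T}Q_{k}a)\,\|b\|^{2}.
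\]
Hence $R_{j}R_{j}^{\T}\preceq 2^{j}Q_{k}$. As $R_{1}=\Sigma_{k}$, this proves the
first part of (\ref{EQ:pointwise}). The second part follows by induction on $j$
from $\|m_{k}\|\leq 1$ and
\[
\left\|\Lambda_{k}[x^{\otimes(j+1)}]-m_{k}\otimes\Lambda_{k}[x^{\otimes j}]\right\|_{F}
=\|R_{j}\|_{F}\leq(2^{j}\tr Q_{k})^{1/2}.
\]

By (\ref{EQ:total}), the sum of $E\tr Q_{k}$ over all $k$ is at most
$\tr\Sigma_{0}\leq 1$, which gives the first part of (\ref{EQ:averages}). For the
second, put $g_{k}=E\tr(G\Sigma_{k})$. Since $\tr G=1$, we have
$\tr(G\Sigma_{k}^{2})\geq\{\tr(G\Sigma_{k})\}^{2}$, and so
\begin{equation}
g_{k}-g_{k+1}=E\tr(GQ_{k})\geq\tfrac{1}{2}E\tr(G\Sigma_{k}^{2})\geq\tfrac{1}{2}g_{k}^{2}.
\label{EQ:decay}
\end{equation}
Thus $1/g_{k+1}-1/g_{k}\geq 1/2$ as long as $g_{k+1}>0$, and therefore
$g_{K}\leq 2/K$. Summing the first inequality in (\ref{EQ:decay}) over the second
stage gives $\overline{E}\tr(G\Sigma_{k}^{2})\leq 2g_{K}/K\leq 4/K^{2}$.
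\hfill$\square$

\vspace{.2cm}
\noindent\textbf{A.2. Fluctuations of the Covariance}

At step $k$, define for $0\leq j\leq q-2$ the symmetric matrix polynomial
$h_{j}$ and the scalar $\Gamma_{kj}$ by
\[
h_{j}(x)=T(x^{j},m_{k}^{q-2-j},\cdot,\cdot),\qquad
\Gamma_{kj}=\Lambda_{k}[y^{\T}h_{j}(x)y]-\langle\Lambda_{k}[h_{j}],\Sigma_{k}\rangle .
\]
For example, when $q=3$ and $j=1$, $\Gamma_{kj}$ is the third central moment
$\Lambda_{k}[T(y,y,y)]$. The next lemma is the main step of the paper.

\begin{lemma}
\label{LEM:cov}
For $0\leq j\leq q-2$, one has $\overline{E}|\Gamma_{kj}|\leq C/K$.
\end{lemma}

\noindent\textbf{Proof.} Define the positive definite matrices
\[
A_{k}=I+K\Sigma_{k},\qquad B_{k}=I+K\Lambda_{k+1}[yy^{\T}],\qquad
Z_{k}=A_{k}^{-1/2}B_{k}A_{k}^{-1/2},
\]
and let $J_{k}=E_{k}\|Z_{k}^{1/2}-I\|_{F}^{2}$. By (\ref{EQ:total}),
$E_{k}B_{k}=A_{k}$ and $B_{k}\succeq A_{k+1}$. In particular $E_{k}Z_{k}=I$.
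Apply the inequality $(\sqrt{t}-1)^{2}\leq t-1-\log t$ to the eigenvalues of
$Z_{k}$. This gives
\[
J_{k}\leq-E_{k}\log\det Z_{k}\leq\log\det A_{k}-E_{k}\log\det A_{k+1}.
\]
Since $0\leq\log\det A_{k}\leq K\tr\Sigma_{k}\leq K$, summing over the second
stage yields
\begin{equation}
\overline{E}J_{k}\leq 1.
\label{EQ:J}
\end{equation}

Now fix $k$ and $j$, and drop the subscript $k$ from $A_{k}$, $B_{k}$ and
$Z_{k}$. Write $h_{j}(x)=\sum_{a}(x^{\otimes j})_{a}T_{a}$, where
$a=(a_{1},\ldots,a_{j})$ ranges over $\{1,\ldots,n\}^{j}$ and
\[
T_{a}=T(e_{a_{1}},\ldots,e_{a_{j}},m_{k}^{q-2-j},\cdot,\cdot).
\]
These matrices are symmetric. Since $\|m_{k}\|\leq 1$, definition (\ref{DEF:G})
gives $\sum_{a}\|T_{a}v\|^{2}\leq v^{\T}Gv$ for all $v$, that is,
$\sum_{a}T_{a}^{2}\preceq G$. Consequently,
\begin{equation}
U_{k}\equiv\sum_{a}\tr(T_{a}AT_{a}A)\leq\sum_{a}\tr(T_{a}^{2}A^{2})
\leq\tr(GA^{2})\leq 2+2K^{2}\tr(G\Sigma_{k}^{2}).
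\label{EQ:U}
\end{equation}
By (\ref{EQ:averages}), $\overline{E}U_{k}\leq 10$.

Let $H=\sum_{a}(\xi_{j})_{a}T_{a}$ be the unbiased estimator of $h_{j}(x)$
computed from the new batch. By (\ref{EQ:tower}) and Theorem \ref{THM:design},
\[
E_{k}H=\Lambda_{k}[h_{j}],\qquad
E_{k}\Lambda_{k+1}[y^{\T}Hy]=\Lambda_{k}[y^{\T}h_{j}(x)y].
\]
With $\widetilde{H}=A^{1/2}HA^{1/2}$, we therefore have
\begin{equation}
K\Gamma_{kj}=E_{k}\tr\{H(B-A)\}
=E_{k}\tr\left\{\widetilde{H}(Z^{1/2}+I)(Z^{1/2}-I)\right\}.
\label{EQ:Gamma}
\end{equation}

It remains to bound the second moments of $\widetilde{H}$ and
$\widetilde{H}Z^{1/2}$. Applying (\ref{EQ:xi}) to each matrix entry gives
\[
E_{k}\|\widetilde{H}\|_{F}^{2}\leq 2^{j}\sum_{a}\|A^{1/2}T_{a}A^{1/2}\|_{F}^{2}=2^{j}U_{k}.
\]
Next,
\[
\|\widetilde{H}Z^{1/2}\|_{F}^{2}=\tr(HAHB)
=\|A^{1/2}H\|_{F}^{2}+K\Lambda_{k+1}\left[\|A^{1/2}Hy\|^{2}\right].
\]
The first term is again handled by (\ref{EQ:xi}). In the second term, both $H$
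and $\Lambda_{k+1}$ depend on the batch. However, each coordinate of $A^{1/2}Hy$
has the form $\langle\xi_{j},p(x)\rangle$, where $p$ is affine and does not
depend on the batch. So (\ref{EQ:tower}) and (\ref{EQ:variance}) apply, and
\[
E_{k}\|\widetilde{H}Z^{1/2}\|_{F}^{2}
\leq 2^{j}\sum_{a}\left\{\|A^{1/2}T_{a}\|_{F}^{2}
+K\Lambda_{k}\left[\|A^{1/2}T_{a}y\|^{2}\right]\right\}=2^{j}U_{k}.
\]
The Cauchy--Schwarz inequality in (\ref{EQ:Gamma}) now gives
$K|\Gamma_{kj}|\leq 2(2^{j}U_{k}J_{k})^{1/2}$. Using it once more, together with
(\ref{EQ:J}) and $\overline{E}U_{k}\leq 10$, we obtain
$K\,\overline{E}|\Gamma_{kj}|\leq 2(10\cdot 2^{j})^{1/2}$. \hfill$\square$

\vspace{.2cm}
\noindent\textbf{A.3. The Quadratic Approximation}

Let
\[
F_{k}=f(m_{k})+\binom{q}{2}\left\langle T(m_{k}^{q-2},\cdot,\cdot),\Sigma_{k}\right\rangle
\]
be the value that $\Lambda_{k}$ assigns to the second order Taylor polynomial of
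$f$ at $m_{k}$. We show that $F_{k}$ is close to $\Lambda_{k}[f]$, and that some
candidate nearly attains it.

\begin{lemma}
\label{LEM:taylor}
One has $\overline{E}\left|\Lambda_{k}[f]-F_{k}\right|\leq C/K$.
\end{lemma}

\noindent\textbf{Proof.} Since $T$ is symmetric and multilinear, the polynomial
identity
\[
a^{q}=b^{q}+qb^{q-1}(a-b)+(a-b)^{2}\sum_{j=0}^{q-2}(q-1-j)a^{j}b^{q-2-j}
\]
gives
\[
f(x)=f(m_{k})+qT(m_{k}^{q-1},y)+\sum_{j=0}^{q-2}(q-1-j)\,y^{\T}h_{j}(x)y .
\]
The coefficients $q-1-j$ sum to $\binom{q}{2}$, and $\Lambda_{k}[y]=0$. Hence
\[
\Lambda_{k}[f]-F_{k}=\sum_{j=0}^{q-2}(q-1-j)
\left\{\Gamma_{kj}+\left\langle\Lambda_{k}[h_{j}]-h_{j}(m_{k}),\Sigma_{k}\right\rangle\right\}.
\]
By (\ref{EQ:pointwise}), each inner product is at most
\[
\left\|\Lambda_{k}[x^{\otimes j}]-m_{k}^{\otimes j}\right\|_{F}\|\Sigma_{k}\|_{F}\leq C\tr Q_{k}
\]
in absolute value. The claim follows from (\ref{EQ:averages}) and Lemma
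\ref{LEM:cov}. \hfill$\square$

\begin{lemma}
\label{LEM:candidate}
Let $f^{*}=\max_{x\in\mathcal{C}(\Lambda)}f(x)$. For $K\leq k<2K$, with
probability one,
\[
F_{k}\leq f^{*}+q^{2}\{\tr(G\Sigma_{k}^{2})\}^{1/2}+C\tr Q_{k}.
\]
\end{lemma}

\noindent\textbf{Proof.} Write $m=m_{k}$ and $\Sigma=\Sigma_{k}$. Let $z$ and $w$
be as in (\ref{DEF:candidate}), and let $E_{s}$ denote the average over
$s\in\mathcal{S}$. Then
\[
\|z\|^{2}=\tr\Sigma\leq 1,\qquad E_{s}z=0,\qquad E_{s}zz^{\T}=\Sigma,\qquad E_{s}z^{\otimes 3}=0.
\]
For an independent copy $z'$, we have
$\langle z,z'\rangle=\sum_{i}\lambda_{i}s(i)s'(i)\in[-1,1]$. By four-wise
independence, for every $j\geq 4$,
\begin{equation}
\|E_{s}z^{\otimes j}\|_{F}^{2}=E_{s,s'}\langle z,z'\rangle^{j}
\leq E_{s,s'}\langle z,z'\rangle^{4}\leq 3\|\Sigma\|_{F}^{4}.
\label{EQ:z}
\end{equation}

Put $\tau=\langle m,z\rangle$, so that $\|w\|^{2}=1+2\tau$ and $|\tau|\leq 1/2$.
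The effect of normalizing $w$ is controlled by the inequality
\begin{equation}
f(w)(1-q\tau)\leq f^{*}+C\tau^{4}.
\label{EQ:normalize}
\end{equation}
To prove it, note that $f^{*}\geq 0$, because $0$ is a candidate, and that
$f(w)\leq f^{*}\|w\|^{q}$ by homogeneity. If $q\tau\leq 1$, then
\[
\|w\|^{q}(1-q\tau)\leq e^{q\tau}(1-q\tau)\leq 1,
\]
so the left side of (\ref{EQ:normalize}) is at most $f^{*}$. If $q\tau>1$, it is
at most $2^{q/2}q\tau\leq 2^{q/2}(q\tau)^{4}$.

Now expand $f(m+z)(1-q\langle m,z\rangle)$ into homogeneous terms in $z$. Their
coefficient tensors have Frobenius norm at most $C$. The terms of degrees one
and three have mean zero. By (\ref{EQ:z}), the terms of degree four or more have
mean $O(\|\Sigma\|_{F}^{2})$, and so does $\tau^{4}$. The terms of degrees zero
and two have total mean $F_{k}-q^{2}T(m^{q-1},\Sigma m)$. Averaging
(\ref{EQ:normalize}) thus gives
\[
F_{k}\leq f^{*}+q^{2}T(m^{q-1},\Sigma m)+C\|\Sigma\|_{F}^{2}.
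\]
Finally, $T(m^{q-1},\Sigma m)^{2}\leq m^{\T}\Sigma G\Sigma m\leq\tr(G\Sigma^{2})$
by (\ref{DEF:G}), and $\|\Sigma\|_{F}^{2}\leq 2\tr Q_{k}$ by
(\ref{EQ:pointwise}). \hfill$\square$

\vspace{.2cm}
\noindent\textbf{A.4. Proofs of Theorems \ref{THM:main}, \ref{THM:time} and \ref{THM:lower}}

\vskip .1in
\noindent\textbf{Proof of Theorem \ref{THM:main}.} By scaling, assume
$\|T\|_{F}=1$. Identity (\ref{EQ:tower}) gives $E\Lambda_{k}[f]=\Lambda[f]$ for
every $k$. Lemmas \ref{LEM:taylor} and \ref{LEM:candidate}, Jensen's inequality
and (\ref{EQ:averages}) then give
\[
\Lambda[f]\leq\overline{E}F_{k}+\frac{C}{K}\leq f^{*}+\frac{2q^{2}}{K}+\frac{C}{K}.
\]
In view of (\ref{DEF:K}), this is (\ref{EQ:rounding}).

Every candidate is a unit vector or zero. So (\ref{EQ:sos}) follows from
(\ref{EQ:rounding}) whenever $\max_{S^{n-1}}f\geq 0$, and in particular for odd
$q$. For even $q$, let $T_{0}$ be the symmetric tensor of the form $\|x\|^{q}$,
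and let $T'$ be the orthogonal projection of $T$ onto the complement of $T_{0}$.
Then $\|T'\|_{F}\leq\|T\|_{F}$, and the form $f'$ of $T'$ differs from $f$ by a
constant on the sphere. The uniform average of $x^{\otimes q}$ over the sphere is
rotation invariant, hence a multiple of $T_{0}$. Therefore $f'$ has mean zero and
a nonnegative maximum. Applying the previous case to $f'$ proves (\ref{EQ:sos}).

For (\ref{EQ:moments}), let $X$ be the point nearest to $\Lambda[x^{\otimes q}]$
in the convex hull of $\{x^{\otimes q}:x\in S^{n-1}\}$. Take
$T=\Lambda[x^{\otimes q}]-X$. Then $\max_{S^{n-1}}f=\langle T,X\rangle$, so
\[
\|T\|_{F}^{2}=\Lambda[f]-\max_{S^{n-1}}f\leq C\|T\|_{F}/D
\]
by (\ref{EQ:sos}). \hfill$\square$

\vskip .1in
\noindent\textbf{Proof of Theorem \ref{THM:time}.} (i) Assume $\|T\|_{F}=1$. Let
$P$ be the orthogonal projection onto the span of the leading
$d=\min\{n,\lceil 9q^{2}/\eps^{2}\rceil\}$ eigenvectors of $G$. The remaining
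eigenvalues are at most $\eps^{2}/(9q^{2})$. Replacing $x$ by $Px$ in one argument
of $T$ at a time, and using (\ref{DEF:G}), gives
\[
|f(x)-f(Px)|\leq\eps/3\qquad\text{for }\|x\|\leq 1.
\]
Computing $G$, $P$ and the restricted tensor takes $O(n^{q+1})$ operations. The
restricted tensor has Frobenius norm at most one, and we now work in $\R^{d}$.

Choose $D=O(1/\eps)$ with $D\geq 4q$ so that the last term in
(\ref{EQ:rounding}) is at most $\eps/3$. The monomials of degree at most $2D$ in
which $x_{1}$ has exponent zero or one form a basis of $\mathcal{P}_{2D}$. Taking
the values of $\Lambda$ on the nonconstant ones as coordinates, the relaxation is
a semidefinite program of size $(2d)^{O(D)}$.

Its feasible set is bounded. Indeed,
$\Lambda[x^{2\alpha}]\leq\Lambda[\|x\|^{2|\alpha|}]=1$ for every multi-index with
$|\alpha|\leq D$, so all coordinates lie in $[-1,1]$ by the Cauchy--Schwarz
inequality. The uniform distribution on the sphere has a positive definite
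rational moment matrix of encoding length $(2d)^{O(D)}$. Hence the feasible set
contains a ball of radius $\exp\{-(2d)^{O(D)}\}$ around this point. After rounding
the objective to rational coefficients, the ellipsoid method \citep{GLS88} finds,
in time $(2d)^{O(D)}$, a feasible $\Lambda$ with
$\Lambda[f]\geq\sos_{D}(f)-\eps/3$.

Listing $\mathcal{C}(\Lambda)$ takes time $(2d)^{O(D)}=(1/\eps)^{O(1/\eps)}$ as
well. The best candidate has nonnegative value. By (\ref{EQ:rounding}), it also
has value at least $\max_{S^{d-1}}f-2\eps/3$. It is therefore within $2\eps/3$ of
the maximum over the unit ball of $\R^{d}$, and within $\eps$ of the maximum over
the unit ball of $\R^{n}$.

(ii) Regard $x=(x_{1},\ldots,x_{q})$ as one real vector of dimension at most
$2qn$, and put $f(x)=q^{q/2}\,\mathrm{Re}\,T(x_{1},\ldots,x_{q})$. On the unit
ball, $q^{q/2}\prod_{i}\|x_{i}\|\leq 1$, with equality when all
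$\|x_{i}\|^{2}=1/q$. Thus the maximum of $f$ on the ball is $\|T\|_{\sigma}$.
Passing to real coordinates multiplies the Frobenius norm by at most $\sqrt{2}$
per argument, and symmetrization does not increase it. So the symmetric tensor of
$f$ has norm at most $(2q)^{q/2}\|T\|_{F}$. Apply (i) with accuracy
$(2q)^{-q/2}\eps$. If $f(\hat{x})>0$, normalize the $q$ blocks of $\hat{x}$.
Otherwise $\|T\|_{\sigma}\leq\eps\|T\|_{F}$, and any unit vectors will do.
\hfill$\square$

\vskip .1in
\noindent\textbf{Proof of Theorem \ref{THM:lower}.} Suppose that such an
algorithm exists. Choose $\gamma>0$ and $\beta$ with $\alpha<\beta<1-4\gamma$, and
let $\lambda=n^{1/2+\gamma}$. Let $Y$ be either $W$ or
$W+\lambda v^{\otimes 3}$. The tensor $Y\otimes e_{1}^{\otimes(q-3)}$ has the same
spectral and Frobenius norms as $Y$, so we may take $q=3$.

A $1/6$-net of the sphere can be chosen with at most $13^{n}$ points, and
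$\|W\|_{\sigma}$ is at most twice the maximum of $|W|$ over triples from this net.
A union bound shows that $\|W\|_{\sigma}\leq 8\sqrt{n}$ with probability tending
to one. Also $\|Y\|_{F}\leq 2n^{3/2}$ with probability tending to one. On these
events, $\|Y\|_{\sigma}=o(\lambda)$ without the signal, and
$\|Y\|_{\sigma}\geq\lambda-o(\lambda)$ with it.

Run the algorithm $\lceil\log n\rceil$ times with $\eps=n^{\gamma-1}/10$, and take
the median. With probability tending to one, its error is at most $\lambda/5$.
Comparing the median with $\lambda/2$ then distinguishes the two cases. The total
time is $\exp\{O(n^{\alpha}\log n)\}\leq\exp\{O(n^{\beta})\}$, contrary to (A3).
\hfill$\square$

\vspace{.2cm}
\noindent\textbf{A.5. Proofs of Theorems \ref{THM:sep} and \ref{THM:definetti}}

\vskip .1in
\noindent\textbf{Proof of Theorem \ref{THM:sep}.} (i) Replace $M$ by its traceless
part. This shifts the objective by a constant and does not increase $\|M\|_{F}$.
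Some diagonal entry of $M$ is now nonnegative, which gives a product state
$\pi_{0}$ with $\tr(M\pi_{0})\geq 0$. Consider the real form of degree $2r$
\[
f(x_{1},\ldots,x_{r})=r^{r}\tr\left\{M(x_{1}x_{1}^{*}\otimes\cdots\otimes x_{r}x_{r}^{*})\right\}.
\]
As in the proof of Theorem \ref{THM:time}(ii), its maximum on the unit ball is
$\max_{\mathrm{Sep}}\tr(M\sigma)$, and its symmetric tensor has norm at most
$(2r)^{r}\|M\|_{F}$. Apply Theorem \ref{THM:time}(i) with accuracy
$(2r)^{-r}\eps$. If $f(\hat{x})>0$, normalize the blocks of $\hat{x}$. Otherwise
return $\pi_{0}$.

(ii) We use Gilbert's method \citep{G66}, with (i) as an approximate oracle. Let
$\sigma^{*}$ be the separable state nearest to $\rho$, at distance $\delta^{*}$.
Start from any product state $\sigma$. At each step put $M=\rho-\sigma$ and
$\delta=\|M\|_{F}$, and stop if $\delta\leq\eps$. Otherwise compute $\pi$ by (i).
Then
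\[
\tr\{M(\pi-\sigma)\}\geq\tr\{M(\sigma^{*}-\sigma)\}-\eps\delta
\geq\delta(\delta-\delta^{*}-\eps).
\]
If the left side is at most $\eps\delta$, then $\delta\leq\delta^{*}+2\eps$, and we
stop. If not, replace $\sigma$ by $\sigma+(\eps\delta/2)(\pi-\sigma)$. Any two
states are at Frobenius distance at most $\sqrt{2}$. So the new matrix is a convex
combination of $\sigma$ and $\pi$, and its squared distance to $\rho$ is at most
$(1-\eps^{2}/2)\delta^{2}$. The procedure stops after
$O\{\eps^{-2}\log(1/\eps)\}$ steps. \hfill$\square$

\vskip .1in
\noindent\textbf{Proof of Theorem \ref{THM:definetti}.} We use the known
correspondence between partial transposes and real sums of squares
\citep{DPS04,FF21}, and include the argument. Define a linear functional $\Lambda$
on polynomials in $(u,\bar{u})$ of degree at most $2N$ as follows. It vanishes on
monomials whose degrees in $u$ and $\bar{u}$ differ, and
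\[
\Lambda[(uu^{*})^{\otimes j}]=\rho_{j},\qquad 0\leq j\leq N.
\]
This is consistent because $\rho$ is bosonic. Since $\rho_{j}$ is a partial trace
of $\rho_{j+1}$, the functional vanishes on multiples of $\|u\|^{2}-1$, and so it
depends only on values on the sphere. It is real on real-valued polynomials
because each $\rho_{j}$ is Hermitian.

Let $p$ have degree at most $N$. Write $p=\sum_{c}p_{c}$, where $p_{c}$ collects
the monomials whose degree in $u$ exceeds that in $\bar{u}$ by $c$. Then
$\Lambda[|p|^{2}]=\sum_{c}\Lambda[|p_{c}|^{2}]$. After multiplying its monomials by
powers of $\|u\|^{2}$, we may write
$p_{c}=v^{*}(u^{\otimes a}\otimes\bar{u}^{\otimes b})$ for some vector $v$, with
$a+b\leq N$. Thus $\Lambda[|p_{c}|^{2}]=v^{*}\rho'v$, where $\rho'$ is the partial
transpose of $\rho_{a+b}$ on its last $b$ sites. The matrix $\rho'$ is a partial
trace of a partial transpose of $\rho$, so it is positive semidefinite.

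Hence $\Lambda$ is a pseudo-expectation of level $N$ in the real variable
$x=(\mathrm{Re}\,u,\mathrm{Im}\,u)\in S^{2n-1}$. Apply (\ref{EQ:moments}) with
$q=2t$ and $D=N$. The matrix $(uu^{*})^{\otimes t}$ is the image of
$x^{\otimes 2t}$ under a tensor product of $2t$ linear maps, each of norm
$\sqrt{2}$. The required distance is therefore at most $2^{t}C/N$.
\hfill$\square$

\end{document}
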